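\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\fM}{\mathfrak{m}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\la}{\lambda}
\newcommand{\pH}{{}^{\mathrm p}\mathcal{H}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\Sol}{Sol}
\DeclareMathOperator{\rank}{rank}
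\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\sh}{sh}

\begin{document}

\title[Lyubeznik numbers of arbitrary ideals]{Lyubeznik numbers of arbitrary
ideals and the classification of Lyubeznik tables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $I$ be an ideal of a regular local ring $R$ containing a field. We compute
all the Lyubeznik numbers of $R/I$ from the socles of the local cohomology
modules supported on its general hyperplane sections. At a closed point of an
algebraic set, over $\bC$ or over an algebraically closed field of positive
characteristic, this expresses them as the homology of an explicit complex of
finite dimensional vector spaces. For squarefree monomial ideals we recover the
description of \`Alvarez Montaner and Vahidi by linear strands. We then
determine exactly which matrices are Lyubeznik tables, and show that each of
them is the table of a squarefree monomial ideal. We also determine the tables
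of equidimensional rings and of complete domains.
\end{abstract}

\maketitle

\section{Introduction}

Let $(R,\fM,k)$ be an $n$-dimensional regular local ring containing a field, and
let $I$ be an ideal with $\dim R/I=d$. By the work of C.~Huneke and R.~Y.~Sharp
\cite{HS} and G.~Lyubeznik \cite{Ly93,Ly97}, the Bass numbers
$$\la_{p,i}(R/I):=\dim_k\Ext^p_R(k,H^{n-i}_I(R))$$
are finite and depend only on the completion of $R/I$. They are therefore defined
for every Noetherian local ring containing a field. They vanish unless
$0\le p\le i\le d$, and the upper triangular matrix $\Lambda(R/I)=(\la_{p,i})$
is called the \emph{Lyubeznik table}.

These invariants have topological descriptions for isolated singularities
\cite{GS,BB}, and $\la_{d,d}$ counts the components of a graph \cite{Ly06,Zh}.
In general they are dimensions of stalks of perverse cohomology sheaves
\cite{RSW,BBLSZ}, and in positive characteristic there is an algorithm for them
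\cite{KS}. Much more is known for a squarefree monomial ideal $I$. Following
work of K.~Yanagawa \cite{Ya}, J.~\`Alvarez Montaner and A.~Vahidi
\cite[Cor.~4.2]{AV} proved that each column of the table is the homology of a
complex of finite dimensional vector spaces, read off from a linear strand of
the Alexander dual ideal $I^\vee$. This description was developed further in
\cite{AY,HSW}, and face rings of simplicial posets are studied in \cite{SY}.

The set of all possible tables has been known in dimension at most two
\cite{Ka,Wa}. In higher dimension there are necessary conditions: an Euler
characteristic formula, the consecutiveness theorem and the inequalities of
\cite[\S2]{AY}, and vanishing results under Serre's conditions \cite{AYs}. The
problem of a full description is raised in \cite[\S2]{AY}.

In this work we remove the monomial hypothesis from the theorem of \`Alvarez
Montaner and Vahidi, and we solve this problem. In Section~3 we show that the
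whole table of any local ring containing a field is determined by the socles of
the modules $H^r_{I+(y_1,\dots,y_j)}(R)$, for general $y_1,y_2,\dots$, and by the
natural maps between them (Theorem~\ref{thm:socles}).

In Section~4 we make this topological. Let $X\subseteq\bA^n$ be any closed
algebraic set through the origin, and let $X=X_0\supseteq X_1\supseteq\cdots$ be
its sections by a general flag of linear subspaces. We prove that $\la_{p,i}$
is the dimension of the $p$-th homology of a complex
$$0\longleftarrow h^i(X_0)\longleftarrow h^i(X_0,X_1)\longleftarrow
h^{i-1}(X_1,X_2)\longleftarrow h^{i-2}(X_2,X_3)\longleftarrow\cdots$$
(Theorem~\ref{thm:complex}). Over $\bC$, $h$ is the shifted singular cohomology
of complex links. In positive characteristic it is \'etale cohomology with
compact supports and coefficients in the prime field. For an arbitrary
arrangement of linear subspaces we get a purely combinatorial formula, and for
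coordinate subspaces it is the formula of \cite{AV}.

Section~5 contains the classification (Theorem~\ref{thm:class}). Write $e_{p,i}$
for the matrix with a $1$ in position $(p,i)$ and zeros elsewhere. \emph{A matrix
is the Lyubeznik table of a $d$-dimensional local ring containing a field if and
only if it is the sum of $e_{d,d}$ and of matrices of the form}
$$e_{p,i}+e_{p+r,\,i+r-1},\qquad 0\le p<i,\quad r\ge2,\quad i+r-1\le d .$$
\emph{Every such matrix is the table of a squarefree monomial ideal, over every
field.} So the linear strands in \cite{AV} already produce all Lyubeznik tables.
The tables of complete domains with algebraically closed residue field are
exactly those of trace one (Theorem~\ref{thm:domain}).

In Section~6 we extend to all ideals the bound of \cite{AV} for the injective
dimension in terms of the small support. We also show that the Bass numbers of a
single module $H^r_I(R)$ at $\fM$ can be any finite sequence.

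Several ideas come from earlier work. Computing local cohomology along a filter
regular sequence goes back to \cite{NS}, and is applied to Lyubeznik numbers in
\cite{KS}. General flags compute the perverse filtration on the cohomology of a
complex affine variety, by work of Beilinson and of de Cataldo and Migliorini
\cite{dCM}; their theorem essentially covers Theorem~\ref{thm:complex} for
homogeneous ideals over $\bC$. Massey \cite{Ma} computes stalks of perverse
sheaves by iterated vanishing cycles. In positive characteristic we rely on the
Artin vanishing theorem of \cite{BBLSZ}. The necessity part of the classification
can also be extracted from the spectral sequence used in \cite{Wa,AY}. A passage
from reducible to irreducible examples was made, for another question on
Lyubeznik numbers, in \cite{Wang}.

\section{Local cohomology modules and perverse sheaves}

In what follows $R$ is either a regular local ring as above, or the polynomial
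ring $k[x_1,\dots,x_n]$ with $\fM=(x_1,\dots,x_n)$. We consider ideals
$I\subseteq\fM$. In the polynomial case $d$ and $\la_{p,i}$ refer to the
localization at $\fM$, and they do not change when $k$ is extended. We set
$$M^i(I):=H^{n-i}_I(R),\qquad E:=H^n_\fM(R),$$
and we also write $M^i(X)$ and $\Lambda(X)$ when $X=V(I)$. This section collects
the known results that we need.

\subsection{Finiteness and vanishing}
Unless another source is given, see \cite{HS,Ly93,Ly97}.

\begin{itemize}
\item[(F1)] The modules $M^i(I)$ have finitely many associated primes. Every
minimal prime of $I$ is associated to one of them.

\item[(F2)] $H^p_\fM(M^i(I))\cong E^{\la_{p,i}}$. For $I\subseteq J$, the kernel,
image and cokernel of the natural map $H^0_\fM(M^i(J))\to H^0_\fM(M^i(I))$ are
finite direct sums of copies of $E$. Indeed, after completion the map is linear
over the ring of differential operators, and a module over that ring supported
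at $\fM$ is injective over $R$ \cite{Ly00}. Hence taking socles commutes with
these kernels, images and cokernels.

\item[(F3)] $\la_{p,i}=0$ unless $0\le p\le i\le d$, and $\la_{d,d}\ne0$. By the
Hartshorne--Lichtenbaum theorem, $M^0(I)_\fM$ is $E$ if $d=0$ and is zero
otherwise. Applying this to the localizations of $R$, one sees that
$\la_{i,i}=0$ for $i<d$ when $R/I$ is equidimensional.

\item[(F4)] Let $R$ be complete and $k$ separably closed. Join two
$d$-dimensional components of $V(I)$ by an edge if they meet in dimension $d-1$.
Then $\la_{d,d}$ is the number of connected components of this graph
\cite{Ly06,Zh}.

\item[(F5)] If $I$ is a squarefree monomial ideal and $R/I$ is Cohen--Macaulay,
then $M^i(I)=0$ for $i\neq d$ \cite{Mu}. Hence
$\Ext^p_R(k,M^d(I))\cong\Ext^{p+n-d}_R(k,R)$ and $\Lambda(R/I)=e_{d,d}$.
\end{itemize}

\subsection{The Riemann--Hilbert correspondence}\label{ss:RH}
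Let $R=k[x_1,\dots,x_n]$. Assume either that $k=\bF=\bC$, or that $k$ is
algebraically closed of positive characteristic and $\bF$ is its prime field.
Sheaves of $\bF$-vector spaces are taken in the classical topology in the first
case and in the \'etale topology in the second. For a closed subset
$X\subseteq\bA^n$, let $\bF_X$ be its constant sheaf extended by zero, and let
$P^i(X):=\pH^i(\bF_X)$ be the $i$-th perverse cohomology sheaf.

\begin{itemize}
\item[(P1)] There is an exact anti-equivalence $\Sol$ from regular holonomic
$D$-modules, respectively $F$-finite $F$-modules, to perverse sheaves on $\bA^n$.
It sends $M^i(X)$ to $P^i(X)$, compatibly with inclusions of closed sets. An
object supported at $\fM$ with socle of dimension $\rho$ goes to
$\bF_{\{0\}}^{\,\rho}$. Moreover
$$\la_{p,i}(X)=\dim_\bF\cH^{-p}(P^i(X))_0 .$$
See \cite[\S2]{BBLSZ} and \cite{RSW} in the first case, and \cite[\S11]{EK} and
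\cite{BB} in the second.

\item[(P2)] Direct image under a finite morphism is exact for the perverse
$t$-structure. In positive characteristic so is $R\Gamma_c(\bA^n,-)$. See
\cite[\S5.2]{Di} and \cite[Thm.~1.1]{BBLSZ}.

\item[(P3)] Let $k=\bC$. Fix an algebraic Whitney stratification of $\bC^n$ in
which $\{0\}$ is a stratum. Let $\ell$ be a general linear form, let $\bB$ be the
closed ball of radius $\varepsilon$ about $0$, and let
$0<\eta\ll\varepsilon\ll1$. On complexes constructible for this stratification,
the functor $K\mapsto R\Gamma(\bB,\bB\cap\ell^{-1}(\eta);K)$ is $t$-exact. Indeed,
it is the stalk at $0$ of the perverse vanishing cycles of $\ell$. These are
$t$-exact, and near $0$ they are supported at $0$ \cite[\S\S4.2, 5.2]{Di}.
\end{itemize}

\section{Local cohomology of hyperplane sections}

For a sequence $y_1,y_2,\ldots$ in $\fM$ put $I_j:=I+(y_1,\dots,y_j)$. We call the
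sequence \emph{general for $I$} if, for every $j\geq 0$, the element $y_{j+1}$
lies in no associated prime of the modules $M^q(I_j)$ other than $\fM$. Such
sequences exist by (F1) and prime avoidance. In a polynomial ring over an infinite
field, general linear forms will do. By (F1) we have
$\dim(R/I_j)_\fM=\max(d-j,0)$, and $I_j$ is $\fM$-primary for $j\gg0$.

We will use the following form of the derived exact couple, first for local
cohomology modules and later for vector spaces.

\begin{lemma}\label{lem:couple}
Suppose given, for each $j\ge0$, a long exact sequence of modules
$$\cdots\longrightarrow M^q_{j+1}\xrightarrow{\ \alpha\ }M^q_j
\xrightarrow{\ \beta\ }G^q_j\xrightarrow{\ \gamma\ }M^{q-1}_{j+1}
\xrightarrow{\ \alpha\ }M^{q-1}_j\longrightarrow\cdots$$
Put $T^q_j=\alpha(M^q_{j+1})$ for $j\ge0$ and $T^q_j=0$ for $j<0$. Consider the
complex
$$C_i:\quad 0\longrightarrow M^i_0\xrightarrow{\ \beta\ }G^i_0
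\xrightarrow{\ \beta\gamma\ }G^{i-1}_1\xrightarrow{\ \beta\gamma\ }G^{i-2}_2
\longrightarrow\cdots$$
with $M^i_0$ in degree $0$. For $p\ge0$ and $q=i-p$ there is an exact sequence
$$0\to\Coker\bigl(T^{q+1}_{p-1}\xrightarrow{\alpha}T^{q+1}_{p-2}\bigr)\to H^p(C_i)
\to\Ker\bigl(T^q_p\xrightarrow{\alpha}T^q_{p-1}\bigr)\to0 .$$
\end{lemma}

\begin{proof}
For $p=0$ this says that $\Ker\beta=T^i_0$. For $p\ge1$, the cocycles in
$C_i^p=G^{q+1}_{p-1}$ form the module $\gamma^{-1}(T^q_p)$. The map $\gamma$ sends
it onto $T^q_p\cap\Ker\alpha$, with kernel $\beta(M^{q+1}_{p-1})$. If $p=1$, this
kernel is the module of coboundaries. If $p\ge2$, the coboundaries are
$\beta(K)$, where $K=\Ker(\alpha\colon M^{q+1}_{p-1}\to M^{q+1}_{p-2})$, and
$$\beta(M^{q+1}_{p-1})/\beta(K)\cong M^{q+1}_{p-1}/(T^{q+1}_{p-1}+K)
\cong T^{q+1}_{p-2}/\alpha(T^{q+1}_{p-1}).\qedhere$$
\end{proof}

Suppose the modules are finite dimensional vector spaces. Let $\rho^q(a,b)$ be the
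rank of $M^q_b\to M^q_a$ for $0\le a<b$, and put $\rho^q(a,b)=0$ for $a<0$. By the
lemma, the dimension of $H^p(C_{p+q})$ is
\begin{equation}\label{eq:ranks}
\rho^q(p,p+1)-\rho^q(p-1,p+1)+\rho^{q+1}(p-2,p-1)-\rho^{q+1}(p-2,p).
\end{equation}

Now fix a sequence general for $I$. Let $V^q_j$ be the socle
$\operatorname{Hom}_R(k,M^q(I_j))$, and put $V^q_j=0$ for $j<0$. For each $q$ the
inclusions $I_j\subseteq I_{j+1}$ give a tower of finite dimensional vector spaces
$$V^q_0\longleftarrow V^q_1\longleftarrow V^q_2\longleftarrow\cdots$$
These towers determine the Lyubeznik table.

\begin{theorem}\label{thm:socles}
For every ideal $I\subseteq\fM$, all $p\geq 0$ and all $q$,
$$\la_{p,p+q}(R/I)=\dim_k\Ker\bigl(V^q_p\to V^q_{p-1}\bigr)
+\dim_k\Coker\bigl(V^{q+1}_{p-1}\to V^{q+1}_{p-2}\bigr).$$
For $0\le a<b$, the image of $M^q(I_b)\to M^q(I_a)$ is a finite direct sum of
copies of $E$. If $\rho^q(a,b)$ denotes their number, then $\la_{p,p+q}(R/I)$ is
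given by \eqref{eq:ranks}.
\end{theorem}

\begin{proof}
We apply Lemma~\ref{lem:couple} to the standard exact sequences
\begin{equation}\label{eq:les}
\cdots\to M^q(I_{j+1})\to M^q(I_j)\to M^q(I_j)_{y_{j+1}}\to M^{q-1}(I_{j+1})
\to\cdots
\end{equation}
Here $T^q_j$ is the $y_{j+1}$-torsion of $M^q(I_j)$. Its associated primes are the
associated primes of $M^q(I_j)$ that contain $y_{j+1}$. Hence
$T^q_j=H^0_\fM(M^q(I_j))$, and its socle is $V^q_j$.

The complex $C_i$ is bounded, since $I_j$ is $\fM$-primary for $j\gg0$. On each
term of positive degree some element of $\fM$ acts invertibly, so
$R\Gamma_\fM(C_i)\cong R\Gamma_\fM(M^i(I))$. By the lemma the cohomology of $C_i$
is $\fM$-torsion, so we also have $R\Gamma_\fM(C_i)\cong C_i$. Therefore
$$H^p(C_i)\cong H^p_\fM(M^i(I))\cong E^{\la_{p,i}} .$$
By (F2), the outer terms of the exact sequence in the lemma are sums of copies of
$E$, and their socles are the cokernel and the kernel in the statement. The
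sequence splits, and the first formula follows.

The image of $M^q(I_b)\to M^q(I_a)$ equals the image of $T^q_{b-1}\to T^q_a$. By
(F2) it is $E^{\rho}$, where $\rho$ is the rank of $V^q_{b-1}\to V^q_a$. This gives
the second formula.
\end{proof}

\section{Lyubeznik numbers of arbitrary ideals}

\subsection{A complex of vector spaces}
Let $k$ and $\bF$ be as in \S\ref{ss:RH}, and let $X=V(I)\subseteq\bA^n$ contain
the origin. Choose linear forms $y_1,y_2,\ldots$ general for $I$, and set
$X_j=V(I_j)$. Only finitely many of these sets are distinct. We define groups
$h^q$ for them as follows.

\begin{itemize}
\item If $k=\bC$, take a stratification as in (P3) in which each $X_j$ is a union
of strata. Let $L_j=X_j\cap\bB\cap\ell^{-1}(\eta)$ be the complex link of $X_j$,
and put
$$h^q(X_j)=\widetilde H^{q-1}(L_j;\bC),\qquad
h^q(X_j,X_{j+1})=H^{q-1}(L_j,L_{j+1};\bC),$$
where $\widetilde H^{-1}(\emptyset;\bC)=\bC$.
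\item In positive characteristic, put
$$h^q(X_j)=H^q_c(X_j,\bF),\qquad
h^q(X_j,X_{j+1})=H^q_c(X_j\setminus X_{j+1},\bF).$$
\end{itemize}
In both cases these are finite dimensional, and there are exact sequences
\begin{equation}\label{eq:pair}
\cdots\to h^q(X_j,X_{j+1})\to h^q(X_j)\to h^q(X_{j+1})\to
h^{q+1}(X_j,X_{j+1})\to\cdots
\end{equation}
Splicing them gives the complex
$$\cM_i:\quad 0\longleftarrow h^i(X_0)\longleftarrow h^i(X_0,X_1)\longleftarrow
h^{i-1}(X_1,X_2)\longleftarrow\cdots$$
with $h^i(X_0)$ in position $0$ and $h^{i-p+1}(X_{p-1},X_p)$ in position $p\ge1$.

\begin{theorem}\label{thm:complex}
For every ideal $I\subseteq\fM$ of $k[x_1,\dots,x_n]$ and all $p,i\ge0$,
$$\la_{p,i}(R/I)=\dim_\bF H_p(\cM_i).$$
\end{theorem}

\begin{proof}
Let $\Phi$ be the functor of (P3) if $k=\bC$, and let $\Phi=R\Gamma_c(\bA^n,-)$
otherwise. Then $\Phi$ is $t$-exact and $\Phi(\bF_{\{0\}})=\bF$. We have
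$H^q\Phi(\bF_{X_j})=h^q(X_j)$, naturally in $j$; for $k=\bC$ this holds because
$X_j\cap\bB$ is contractible. By $t$-exactness, $h^q(X_j)=\Phi(P^q(X_j))$.

Let $0\le a<b$. By Theorem~\ref{thm:socles}, the image of $M^q(I_b)\to M^q(I_a)$ is
$E^{\rho^q(a,b)}$. By (P1), the image of $P^q(X_a)\to P^q(X_b)$ is then the
skyscraper sheaf at $0$ of rank $\rho^q(a,b)$. Since $\Phi$ is exact on perverse
sheaves, we get
\begin{equation}\label{eq:rho}
\rho^q(a,b)=\rank\bigl(h^q(X_a)\to h^q(X_b)\bigr).
\end{equation}
Now apply Lemma~\ref{lem:couple} to the duals of the sequences \eqref{eq:pair}. The
resulting complex $C_i$ is the dual of $\cM_i$. By \eqref{eq:rho}, the number
$\dim H_p(\cM_i)$ is given by \eqref{eq:ranks} with the same $\rho^q(a,b)$ as
$\la_{p,i}(R/I)$.
\end{proof}

\subsection{Subspace arrangements and linear strands}
Let $k$ be any field, and let $X=A_1\cup\dots\cup A_s$ be a union of linear
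subspaces of $\bA^n$. For $\emptyset\neq\sigma\subseteq\{1,\dots,s\}$ put
$A_\sigma=\bigcap_{t\in\sigma}A_t$. Let $N_j$ be the simplicial complex whose
nonempty faces are the $\sigma$ with $\dim A_\sigma\ge j$. Then $N_0$ is a simplex
and $N_0\supseteq N_1\supseteq\cdots$. These are the higher nerves of \cite{DDD}.

\begin{corollary}\label{cor:arr}
The number $\la_{p,i}(X)$ is the dimension of the cohomology, at the term
$H_{i-p}(N_p,N_{p+1};k)$, of the complex of connecting maps
$$0\to H_i(N_0,N_1;k)\to H_{i-1}(N_1,N_2;k)\to\cdots\to H_0(N_i,N_{i+1};k)\to0 .$$
In particular $\Lambda(X)$ depends only on the numbers $\dim A_\sigma$ and on the
characteristic of $k$.
\end{corollary}

\begin{proof}
In characteristic zero, $X$ is defined over a field that embeds in $\bC$. So after
changing the field we may assume that $k$ is as in \S\ref{ss:RH}, and use
coefficients in $\bF$. Choose the forms $y_j$ so that in addition
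$\dim(A_\sigma\cap X_j)=\max(\dim A_\sigma-j,0)$ for all $\sigma$ and $j$. Then
$A_\sigma\cap X_j=\{0\}$ exactly when $\sigma\notin N_{j+1}$.

If $A$ is a linear space of positive dimension, then $\Phi(\bF_A)=0$. For $k=\bC$
the reason is that its complex link is convex and nonempty. In positive
characteristic, projective spaces are $\bF$-acyclic by the Artin--Schreier
sequence. We apply $\Phi$ to the Mayer--Vietoris resolution
$$0\to\bF_{X_j}\to\bigoplus_{|\sigma|=1}\bF_{A_\sigma\cap X_j}\to
\bigoplus_{|\sigma|=2}\bF_{A_\sigma\cap X_j}\to\cdots$$
and obtain $h^q(X_j)\cong H^q(N_0,N_{j+1};\bF)$, naturally in $j$. Finally, apply
Lemma~\ref{lem:couple} to the homology sequences of the triples
$(N_0,N_{j+1},N_{j+2})$, with $M^q_j=H_q(N_0,N_{j+1})$ and
$G^q_j=H_{q-1}(N_{j+1},N_{j+2})$. Its complex $C_i$ is the one in the statement,
and we conclude by \eqref{eq:rho} and \eqref{eq:ranks}.
\end{proof}

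\begin{remark}
Let $I$ be a squarefree monomial ideal and $A_1,\dots,A_s$ the components of
$V(I)$. The Taylor resolution of $I^\vee$ is supported on $N_0$, and the face
$\sigma$ has degree $n-\dim A_\sigma$. Setting all variables equal to $1$ gives
the chain complex of $N_0$, and the filtration by degree is the filtration by the
$N_j$. The Taylor resolution is the direct sum of the minimal resolution and of
trivial complexes $R(-\alpha)\xrightarrow{\,1\,}R(-\alpha)$, which contribute
nothing to the groups $H_q(N_p,N_{p+1})$. So the complex in
Corollary~\ref{cor:arr} is the complex of scalar matrices of the $(n-i)$-linear
strand of $I^\vee$, and we recover \cite[Cor.~4.2]{AV}.
\end{remark}

\section{Classification of Lyubeznik tables}

A \emph{pair of size $d$} is a matrix $e_{p,i}+e_{p+r,i+r-1}$ with $0\le p<i$,
$r\ge2$ and $i+r-1\le d$. Its \emph{level} is $i-p$. We call a matrix
$\Lambda=(\la_{p,i})_{0\le p,i\le d}$ \emph{admissible of size $d$} if
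$\Lambda-e_{d,d}$ is a sum, possibly empty, of pairs of size $d$. For a simplicial
complex $\Delta$ we write $\Lambda(\Delta)$ for the table of the Stanley--Reisner
ring $k[\Delta]$.

\begin{theorem}\label{thm:class}
Let $k$ be any field. For a matrix $\Lambda$ the following are equivalent:
\begin{itemize}
\item[i)] $\Lambda$ is the Lyubeznik table of a $d$-dimensional local ring
containing a field.
\item[ii)] $\Lambda=\Lambda(\Delta)$ for a simplicial complex $\Delta$ with
$\dim k[\Delta]=d$.
\item[iii)] $\Lambda$ is admissible of size $d$.
\end{itemize}
The complex $\Delta$ can be chosen independently of $k$. Moreover, $\Lambda$ is the
table of an equidimensional complete local ring if and only if it is admissible
and $\la_{i,i}=0$ for $i<d$. In that case $\Delta$ can be chosen pure.
\end{theorem}

\subsection{Realization by monomial ideals}
We use two operations on simplicial complexes. All complexes in an argument are
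regarded on one ground set, and $M^i(\Delta)$ means $M^i(I_\Delta)$. The
Mayer--Vietoris sequence, which is natural in $\Delta_1$ and $\Delta_2$, reads
$$\cdots\to M^i(\Delta_1)\oplus M^i(\Delta_2)\to M^i(\Delta_1\cup\Delta_2)
\xrightarrow{\ \partial\ }M^{i-1}(\Delta_1\cap\Delta_2)\to\cdots$$
We write $\langle\sigma\rangle$ for the simplex on a set $\sigma$. The first
operation adds a pair of level one.

\begin{lemma}\label{lem:attach}
Let $\dim k[\Delta]=d$ and $0\le a\le b-2\le d-2$. Choose faces $\tau\subseteq F$
of $\Delta$ with $|\tau|=a$ and $|F|=d$. Let $\sigma$ consist of $\tau$ and $b-a$
new vertices. Then
$$\Lambda(\Delta\cup\langle\sigma\rangle)=\Lambda(\Delta)+e_{a,a+1}+e_{b,b}.$$
\end{lemma}

\begin{proof}
Both $\Delta$ and $\langle F\rangle$ meet $\langle\sigma\rangle$ in
$\langle\tau\rangle$. Since $b,d\ge a+2$, the modules $M^a$ and $M^{a+1}$ vanish
for $\langle F\rangle$ and for $\langle\sigma\rangle$. Hence
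$\partial\colon M^{a+1}(\langle F\rangle\cup\langle\sigma\rangle)\to
M^a(\langle\tau\rangle)$ is an isomorphism. It factors through
$\partial\colon M^{a+1}(\Delta\cup\langle\sigma\rangle)\to M^a(\langle\tau\rangle)$,
which is therefore a split surjection. As $M^i(\langle\tau\rangle)=0$ for $i\ne a$,
we get
$$M^i(\Delta\cup\langle\sigma\rangle)\cong M^i(\Delta)\oplus
M^i(\langle\sigma\rangle)\oplus M^{i-1}(\langle\tau\rangle)$$
for all $i$. The result follows from (F5).
\end{proof}

The second operation raises the level of every pair. Given a table $\Lambda'$ of
size $d-1$, let $\sh(\Lambda')$ be the table of size $d$ obtained by moving
$\Lambda'-e_{d-1,d-1}$ one column to the right and adding $e_{d,d}$. Moving one
column to the right is a bijection from the pairs of size $d-1$ to the pairs of
size $d$ and level at least two.

\begin{lemma}\label{lem:double}
Let $\dim k[\Delta]=d-1\geq 0$, and let $U_1,U_2$ be disjoint sets of $d$ new
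vertices each. For $s=1,2$ put
$$\Sigma_s=\{\sigma\cup\tau\mid \sigma\in\Delta,\ \tau\subseteq U_s,\
|\sigma\cup\tau|\le d\}.$$
Then $\Delta^+=\Sigma_1\cup\Sigma_2$ is pure, $\dim k[\Delta^+]=d$, and
$\Lambda(\Delta^+)=\sh(\Lambda(\Delta))$.
\end{lemma}

\begin{proof}
The complex $\Sigma_s$ is the $(d-1)$-skeleton of the join
$\Delta*\langle U_s\rangle$. The ring of this join is a polynomial ring in $d$
variables over $k[\Delta]$, so it has depth at least $d$. The $(d-1)$-skeleton of a
complex whose ring has depth at least $d$ is Cohen--Macaulay \cite{Sm}. Thus
$k[\Sigma_s]$ is Cohen--Macaulay of dimension $d$, and $\Delta^+$ is pure.

We have $\Sigma_1\cap\Sigma_2=\Delta$. By (F5) and the Mayer--Vietoris sequence,
$M^i(\Delta^+)\cong M^{i-1}(\Delta)$ for $i<d$, and there is an exact sequence
$$0\to M^d(\Sigma_1)\oplus M^d(\Sigma_2)\to M^d(\Delta^+)\to M^{d-1}(\Delta)\to0 .$$
Applying $\Ext^\bullet_R(k,-)$ gives $\la_{p,d}(\Delta^+)=\la_{p,d-1}(\Delta)$ for
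$p\le d-2$, and
$$\la_{d-1,d}(\Delta^+)-\la_{d-1,d-1}(\Delta)+2-\la_{d,d}(\Delta^+)=0 .$$
Each $\Sigma_s$ is connected in codimension one, being Cohen--Macaulay, and the two
share a face with $d-1$ vertices. So $\la_{d,d}(\Delta^+)=1$ by (F4), and
$\la_{d-1,d}(\Delta^+)=\la_{d-1,d-1}(\Delta)-1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:class}]
It is clear that ii) implies i).

Assume i). After completing we may write the ring as $R/I$ and use
Theorem~\ref{thm:socles}. By (F3), the tower $V^0_\bullet$ is zero for $j<d$ and
is $k$, with bijective maps, for $j\ge d$. It contributes $e_{d,d}$ to the table.
For $q\ge1$, the tower $V^q_\bullet$ is zero for $j\ge d$. A finite chain of linear
maps is a direct sum of intervals, that is, of chains equal to $k$ with identity
maps for $a\le j\le b$ and zero elsewhere. Such an interval has a one-dimensional
kernel at $j=a$ and a one-dimensional cokernel at $j=b$. It therefore contributes
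$$e_{a,\,a+q}+e_{b+2,\,b+q+1}.$$
We have $b+q+1\le d$ by (F3), so this is a pair of size $d$, with $r=b-a+2$. This
proves iii).

We prove that iii) implies ii) by induction on $d$. For $d=0$ take
$\Delta=\{\emptyset\}$. For $d\ge1$, separate the pairs of level one and write
$$\Lambda=\sh(\Lambda')+\sum_t\,(e_{a_t,a_t+1}+e_{b_t,b_t}),\qquad
0\le a_t\le b_t-2\le d-2,$$
with $\Lambda'$ admissible of size $d-1$. Realize $\Lambda'$ by induction, apply
Lemma~\ref{lem:double} once, and then apply Lemma~\ref{lem:attach} for each $t$. The
resulting complex does not depend on $k$.

If $\la_{i,i}=0$ for $i<d$, then every $b_t$ equals $d$, so the complex is pure.
Conversely, these entries vanish for an equidimensional complete ring by (F3).
\end{proof}

The same construction shows that, in positive characteristic, the known vanishing
under Serre's condition $(S_t)$ (see \cite{AYs}) is the only further constraint.

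\begin{corollary}
Let $t\ge1$. A matrix is the table of a $d$-dimensional equidimensional complete
local ring of prime characteristic satisfying $(S_t)$ if and only if it is
admissible of size $d$ and $\la_{p,i}=0$ whenever $i<d$ and $i-p<t$. Over any
field, such a matrix is the table of a pure complex satisfying $(S_t)$.
\end{corollary}

\begin{proof}
Let $R/I$ be such a ring, and let $\fq\in\Supp M^i(I)$ with $\dim R/\fq=c$. The
vanishing theorem of Peskine and Szpiro \cite[III.4.1]{PS}, applied to $R_\fq$,
gives $i\ge c+\operatorname{depth}(R/I)_\fq\ge\min(c+t,d)$. For $i<d$ it follows
that $\dim\Supp M^i(I)\le i-t$. Hence $\la_{p,i}=0$ for $p>i-t$.

For the converse we use induction on $t$. The cases $t=1$ and $d=0$ follow from
Theorem~\ref{thm:class}. Otherwise no pair of level one occurs, so
$\Lambda=\sh(\Lambda')$, where $\Lambda'$ satisfies the condition for $t-1$. Realize
$\Lambda'$ by a pure complex $\Delta$ satisfying $(S_{t-1})$. The depth lemma for the
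localizations of
$$0\to k[\Delta^+]\to k[\Sigma_1]\oplus k[\Sigma_2]\to k[\Delta]\to0$$
shows that $\Delta^+$ satisfies $(S_t)$.
\end{proof}

\subsection{Realization by domains}

\begin{theorem}\label{thm:domain}
Let $k$ be algebraically closed. A matrix $\Lambda$ is the Lyubeznik table of a
$d$-dimensional complete local domain with coefficient field $k$ if and only if it
is admissible of size $d$ and has trace one. The domain can be chosen to be the
completion of a positively graded domain.
\end{theorem}

\begin{proof}
The conditions are necessary by Theorem~\ref{thm:class}, (F3) and (F4). Assume that
they hold. Then no pair of level one occurs. If $d\le2$, this forces
$\Lambda=e_{d,d}$, and we take a power series ring. So let $d\ge3$. Put $c=d-1$ and
$\overline\Lambda=\Lambda-e_{d,d}$. By Theorem~\ref{thm:class},
$\Lambda=\sh(\Lambda(\Delta))$ for a complex $\Delta$, independent of $k$, with
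$\dim k[\Delta]=c$. We first realize $\overline\Lambda$ in a large dimension, and
then cut the dimension down to $d$.

\medskip\noindent\emph{Step 1: pinching an affine space.}
Write $k[\Delta]=S/J$, where $S$ is a polynomial ring in $m\ge c+2$ variables; we
allow variables to lie in $J$. The elementary symmetric polynomials of degree
greater than $c$ lie in $J$. So the first $c$ of them, $\theta_1,\dots,\theta_c$,
form a system of parameters of $S/J$. Consider the graded subring
$$B=k[\theta_1,\dots,\theta_c]+J\subseteq S .$$
Since $S/J$ is finite over $k[\theta]$, the ring $S$ is finite over $B$. By the
Artin--Tate lemma, $B$ is a finitely generated domain of dimension $m$. Present it
as a quotient of a positively graded polynomial ring $R$, and let
$$Y=\Spec B,\qquad W=\Spec B/J\cong\bA^c,\qquad Z=\Spec S/J .$$
The finite map $\pi\colon\bA^m\to Y$ satisfies $\pi^{-1}(W)=Z$ and
$\pi^{-1}(0)=\{0\}$. It is an isomorphism over $Y\setminus W$, because $B_f=S_f$ for
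$f\in J$. In particular $Y\setminus W$ is smooth, so $M^i(Y)$ is supported in $W$
for $i\neq m$.

We claim that $\Lambda(Y)=e_{m,m}+\overline\Lambda$. The construction is defined
over the prime field, so in characteristic zero we may take $k=\bC$ to prove this.
The sequence
$$0\to\bF_Y\to\pi_*\bF_{\bA^m}\oplus\bF_W\to\pi_*\bF_Z\to0$$
is exact, as one checks on stalks. By (P2), the two middle summands lie in perverse
degrees $m$ and $c$. The last term has perverse cohomology $\pi_*P^i(Z)$, which
vanishes for $i>c$.

Consider the induced map $u\colon\bF_W[c]\to\pi_*P^c(Z)$. On a dense open subset of
$W$ the sheaf $\pi_*\bF_Z$ is locally constant, and there $u$ is a shift of the
inclusion $\bF_W\to\pi_*\bF_Z$. So $u\neq0$. As $W$ is smooth and irreducible,
$\bF_W[c]$ is a simple perverse sheaf, and hence $u$ is injective. The long exact
sequence of perverse cohomology now gives
$$P^i(Y)\cong\pi_*P^{i-1}(Z)\ \ (i\le c),\qquad P^{c+1}(Y)\cong\Coker u,\qquad
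P^m(Y)\cong\pi_*\bF_{\bA^m}[m],$$
and $P^i(Y)=0$ for all other $i$. Take stalks at $0$ and use (P1). We get
$\la_{p,i}(Y)=\la_{p,i-1}(\Delta)$ if $i\le c$, and also if $i=c+1$ and $p<c$. The
last column is $e_{m,m}$. Finally there is an exact sequence
$$\cH^{-c-1}(P^{c+1}(Y))_0\to\bF\to\cH^{-c}(P^c(Z))_0\to\cH^{-c}(P^{c+1}(Y))_0\to0 .$$
Its first term is zero by (F3), since $c+1<m$. Thus
$\la_{c,c+1}(Y)=\la_{c,c}(\Delta)-1$, and the claim is proved.

\medskip\noindent\emph{Step 2: cutting down.}
For $t=m,m-1,\dots,d$ we construct irreducible closed sets $Y_t\supseteq W$ of
dimension $t$, defined by homogeneous ideals of $R$, such that
\begin{itemize}
\item[a)] $M^i(Y_t)$ is supported in $W$ for $i\ne t$;
\item[b)] $\Lambda(Y_t)=e_{t,t}+\overline\Lambda$.
\end{itemize}
We start with $Y_m=Y$. Suppose that $Y_t$ is given and $t>d$. Let $B_t$ be its
coordinate ring and $J_t\subseteq B_t$ the ideal of $W$. Let $\nu$ be a common
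multiple of the degrees of homogeneous generators of $B_t$ and of $J_t$. The linear
system $(J_t)_{2\nu}$ has base locus $W$. It contains $g\cdot(B_t)_\nu$ for a nonzero
$g\in(J_t)_\nu$, and the forms in $(B_t)_\nu$ have only the origin as a common zero.
So this system maps $Y_t\setminus W$ onto a set of dimension at least $t-1\ge2$ in
projective space. By Bertini's theorem \cite[Thm.~6.10]{Jo}, the set
$(Y_t\cap V(f))\setminus W$ is irreducible for a general $f\in(J_t)_{2\nu}$. Every
component of $Y_{t-1}:=Y_t\cap V(f)$ has dimension $t-1>\dim W$. Hence $Y_{t-1}$ is
irreducible.

Lift $f$ to a form in $R$. By a), $M^i(Y_t)_f=0$ for $i\ne t$. The sequence
\eqref{eq:les} for the element $f$ gives $M^i(Y_{t-1})\cong M^i(Y_t)$ for $i<t-1$.
This proves a) for $Y_{t-1}$, and b) for all columns but the last. It also gives an
exact sequence
$$0\to Q\to M^{t-1}(Y_{t-1})\to M^{t-1}(Y_t)\to0,\qquad Q=M^t(Y_t)_f/M^t(Y_t),$$
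in which $M^t(Y_t)$ is a submodule of $M^t(Y_t)_f$. Since $f\in\fM$, we have
$\Ext^p_R(k,Q)\cong\Ext^{p+1}_R(k,M^t(Y_t))$. By b), this is $k$ for $p=t-1$ and zero
otherwise. Also $\la_{t-1,t-1}(Y_t)=0$, because $\overline\Lambda$ has zero diagonal.
So the map
$$k=\Ext^{t-1}_R(k,Q)\to\Ext^{t-1}_R(k,M^{t-1}(Y_{t-1}))$$
is surjective. Its target is nonzero by (F3), so it is bijective. It follows that
$\la_{t-1,t-1}(Y_{t-1})=1$ and $\la_{p,t-1}(Y_{t-1})=\la_{p,t-1}(Y_t)$ for $p<t-1$.
This proves b).

The coordinate ring of $Y_d$ is a positively graded domain with table $\Lambda$. Its
completion is the product of its graded pieces, and is again a domain.
\end{proof}

\subsection{Examples}
Admissibility is a finite system of linear inequalities. Call two positions
adjacent if they form a pair. This graph is bipartite, by the parity of $i-p$. By
Hall's marriage theorem, an upper triangular integer matrix $\Lambda$ is admissible
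if and only if $\Lambda-e_{d,d}$ is nonnegative and, for every set $\mathcal S$ of
positions, the sum of its entries over $\mathcal S$ is at most the sum over the
positions adjacent to a member of $\mathcal S$.

\begin{example}
The Lyubeznik tables in dimension three are exactly the matrices
$$\begin{pmatrix}0&a+b&e&0\\ &0&c&0\\ &&a&e\\ &&&1+b+c\end{pmatrix},
\qquad a,b,c,e\in\mathbb N .$$
For instance, $e_{1,2}+e_{2,2}+e_{3,3}$ satisfies the Euler characteristic formula
and the conditions of \cite[Thm.~2.1, Rem.~2.3]{AY}, but it is not a Lyubeznik table.
\end{example}

\begin{example}
The tables of four-dimensional complete domains with algebraically closed residue
field are exactly the matrices
$$\begin{pmatrix}0&0&a+b&e&0\\ &0&0&c&0\\ &&0&a&e\\ &&&0&b+c\\ &&&&1\end{pmatrix},
\qquad a,b,c,e\in\mathbb N .$$
\end{example}

\section{Bass numbers and injective dimension}

The small support of a module $M$ is the set of primes $\fq$ at which some Bass
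number $\mu_p(\fq,M)$ is nonzero. For monomial ideals, \cite[Thm.~5.9, Rem.~5.10]{AV}
bounds the injective dimension of $H^r_I(R)$ by the length of the longest chain in
the small support. The ungraded form of this bound holds for every ideal, as a short
consequence of a lemma of Lyubeznik.

\begin{proposition}
Let $R$ be any regular ring containing a field, and let $M=H^r_I(R)$. If
$\mu_p(\fq,M)\ne0$, there is a chain of primes
$\fq_0\subsetneq\dots\subsetneq\fq_p=\fq$ with $\mu_j(\fq_j,M)\ne0$ for all $j$.
\end{proposition}

\begin{proof}
We may assume that $p\ge1$ and that $R$ is local with maximal ideal $\fq$. Let
$J^\bullet$ be a minimal injective resolution of $M$. By (F2) and
\cite[Lemma~1.4]{Ly93}, the differentials of $H^0_\fq(J^\bullet)$ vanish. If
$J^{p-1}$ were $\fq$-torsion, the map $J^{p-1}\to J^p$ would be zero, and minimality
would give $J^p=0$. So $\mu_{p-1}(\fq',M)\ne0$ for some $\fq'\subsetneq\fq$, and we
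conclude by induction.
\end{proof}

Over a power series ring we obtain the exact value.

\begin{corollary}
Let $R=k[[x_1,\dots,x_n]]$ and $M=H^{n-i}_I(R)\ne0$. Put $t=\dim\Supp M$ and $q=i-t$.
If $V^q_t\to V^q_{t-1}$ is injective and $V^{q+1}_{t-1}\to V^{q+1}_{t-2}$ is
surjective, then $\id_RM=t-1$. Otherwise $\id_RM=t$.
\end{corollary}

\begin{proof}
N.~Switala and W.~Zhang \cite{SZ} proved that $\id_RM$ is $t-1$ or $t$. For
$\fq\ne\fM$ the support of $M_\fq$ has dimension less than $t$, so $\mu_t(\fq,M)=0$.
Thus $\id_RM=t$ if and only if $\la_{t,i}\ne0$, and Theorem~\ref{thm:socles} applies.
\end{proof}

At a single prime, on the other hand, the Bass numbers of one module are
unconstrained.

\begin{corollary}
Let $m_0,\dots,m_s$ be nonnegative integers, and put $m_p=0$ for $p>s$. There is a
squarefree monomial ideal $I$ in a polynomial ring $R$, and an integer $r$, such that
$\mu_p(\fM,H^r_I(R))=m_p$ for all $p$.
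\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:class} to $e_{s+2,s+2}+\sum_pm_p(e_{p,s+1}+e_{p+2,s+2})$, and
take $r=n-s-1$.
\end{proof}

\section{Questions}

We end with two classes of rings whose tables we have not determined.

\medskip
$\bullet$ {\bf Normal domains.} The construction in Theorem~\ref{thm:domain} gives no
control over normality. Is every table of a simplicial complex satisfying $(S_2)$ also
the table of a complete normal domain?

\medskip
$\bullet$ {\bf Cohen--Macaulay rings in characteristic zero.} In positive
characteristic a Cohen--Macaulay ring has table $e_{d,d}$. In characteristic zero this
fails, for example for generic determinantal rings. Which admissible matrices are
tables of Cohen--Macaulay rings containing $\mathbb Q$?

\end{document}
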